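\documentclass[leqno]{amsart}
\usepackage{amssymb}
\renewcommand{\thesubsubsection}{\thesection.\arabic{subsubsection}}
\numberwithin{subsubsection}{section}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem*{maincor}{Corollary}
\newtheorem{lemm}[subsubsection]{Lemma}
\newtheorem{prop}[subsubsection]{Proposition}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\haut}{haut}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EOp}{\mathsf{E}}
\newcommand{\GOp}{\mathsf{G}}
\newcommand{\LOp}{\mathsf{L}}
\newcommand{\POp}{\mathsf{P}}
\newcommand{\Op}{\mathcal{O}_0}
\newcommand{\M}{\mathcal{M}}
\newcommand{\z}{\mathfrak{z}}

\title[An intrinsic characterization of $E_2$-operads]{An intrinsic characterization of $E_2$-operads\\ in differential graded modules}
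\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a differential graded operad over the integers is weakly equivalent to the chain operad of little $2$-discs if and only if its homology is the Gerstenhaber operad, its product extends to an $A_\infty$-structure, and its components are perfect complexes over the symmetric groups. Over a field of positive characteristic, the same holds after a canonical quadratic \'etale extension.

More precisely, we determine the space of extensions of the given $A_\infty$-structure to an $E_2$-structure. We deduce a classification of the twisted forms of the little $2$-discs operad with its multiplication, and a recognition theorem for operads in spectra.
\end{abstract}

\maketitle

\section*{Introduction}

An $E_n$-operad in differential graded modules (dg-modules) is an operad weakly equivalent to the chain operad $\EOp_n$ of little $n$-discs. For $n=1$ and $n=\infty$, such an operad is recognized by its homology. For $n=2$ this fails over the integers: the homology of $\EOp_2$ is the Gerstenhaber operad $\GOp$, which is not itself an $E_2$-operad. The standard criteria are those of Fiedorowicz~\cite{Fi}, in terms of braid group actions on universal covers, and of Berger~\cite{Be}, in terms of cell decompositions. Both need geometric data which an operad in dg-modules does not carry.

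The aim of this article is to give a criterion which involves the chain complexes only. Our starting point is the paper of Fresse~\cite{Fr}. He shows, over any ring, that a morphism from $\EOp_n$ to the commutative operad is determined by its effect in homology, and he raises the problem of the homotopy automorphisms of $\EOp_2$. We study the morphisms from $\EOp_2$ to an \emph{arbitrary} operad with homology $\GOp$.

\medskip
The ground ring $k$ is noetherian, and its residue fields at maximal ideals have positive characteristic. Examples are $\ZZ$, $\ZZ_p$ and all fields of characteristic $p$. As in~\cite{Fr}, we work in the category $\Op$ of operads which vanish in arity zero.

Let $\POp$ be an operad with $H_*(\POp)=\GOp$. A \emph{multiplication} on $\POp$ is a derived morphism $m:\EOp_1\to\POp$, that is, an $A_\infty$-structure $(m_2,m_3,\dots)$ in $\POp$, such that $m_2$ represents the product $\mu\in\GOp(2)$. We call $\POp$ \emph{admissible} if, for every prime $p$, the complex $\POp(p)$ is perfect over the group ring of the cyclic group $C_p\subset\Sigma_p$. (Perfect means weakly equivalent to a bounded complex of finitely generated projective modules.)

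\begin{mainthm}\label{ThmA}
Let $m$ be a multiplication on an admissible operad $\POp$. There is a quadratic \'etale $k$-algebra $k_m$, compatible with base change, such that the homotopy fiber of
\[
\Map_{\Op}(\EOp_2,\POp)\to\Map_{\Op}(\EOp_1,\POp)
\]
over $m$ is equivalent to the set of $k$-algebra morphisms $k_m\to k$. Every morphism $\EOp_2\to\POp$ in this fiber is a weak equivalence.
\end{mainthm}

A quadratic \'etale algebra over $\ZZ$ has discriminant $1$, and so splits. Moreover, configuration spaces have the equivariant homotopy type of finite free $\Sigma_r$-complexes. We therefore get:

\begin{maincor}
Let $k$ be $\ZZ$ or an algebraically closed field of positive characteristic. An operad $\POp\in\Op$ is an $E_2$-operad if and only if:
\begin{enumerate}
\item[(a)] its homology is isomorphic to the Gerstenhaber operad;
\item[(b)] it admits a multiplication;
\item[(c)] each $\POp(r)$ is a perfect complex of $k[\Sigma_r]$-modules.
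\end{enumerate}
\end{maincor}

No diagonal and no unit on $\POp$ is assumed. In characteristic $p$, condition (c) is only needed for $r=p$. For $p=2$, it says that the $\Sigma_2$-complex $\POp(2)$ is not formal. Theorem~\ref{ThmA} is false over $\mathbb{Q}$. In that case $\GOp$ is admissible, but its commutative multiplication does not extend to a weak equivalence, by Turchin--Willwacher~\cite[Theorem 1]{TW}.

\medskip
The closest earlier results concern characteristic zero. Furusho~\cite{Fu} proved that the pentagon equation for an associator implies the hexagon equations, after the extraction of a square root. Turchin and Willwacher~\cite[Theorem 2]{TW} computed the real deformation cohomology of $\EOp_n\to\EOp_{n+1}$ from the derivations of $\EOp_{n+1}$. In both statements the target is known in advance, and the algebra $k_m$ is an integral counterpart of Furusho's square root. Fresse and Willwacher~\cite{FW} characterized rational $E_n$-operads by their homology for $n\geq3$, assuming a Hopf structure, and an involution when $4\mid n$. We do not treat $n\geq 3$, and we do not know whether (b) follows from (a) and (c).

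\medskip
The multiplication turns the universal $\POp$-algebra into an associative algebra $A$. An extension of $m$ amounts to a suitable section of the map $\z\to A$, where $\z$ is the Hochschild center. This is the chain analogue of the relation between braidings and centers of monoidal categories~\cite{JS}. The center is an $E_2$-algebra by Deligne's conjecture~\cite{MS,HA}.

One can picture $\z$ as recording an arc across a disc and a configuration of points off the arc. In \S\ref{Center} we divide out the part which moves the arc. This leaves an algebra $N$ of the size of $A\otimes A$, with one factor for each side. The ring $k_m$ consists of the functions on the two sides, and admissibility forces the sides to be distinct.

In \S\ref{Extension} we choose a side, split it off, and lift it back to the center. The obstruction to this lifting is a morphism from an algebra of divided power type to an algebra of power series type. We show in \S\ref{Automorphisms} that such morphisms are trivial, and this is the main use of positive characteristic. The concluding section deals with twisted forms, homotopy automorphisms, and operads in spectra.

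\section*{Conventions and background}

Gradings are homological, and $V[1]$ denotes the suspension of $V$. Tensor products, limits and mapping spaces are derived. A complex is \emph{coconnective} if it has no homology in positive degrees.

Let $\GOp^+$ be the operad $\GOp$ with a unit added in arity zero. The module $\GOp^+(r)$ is the homology of the configuration space of $r$ points in the plane. It has a basis of products of Lie monomials in the bracket $\lambda$, which has degree $1$ (see~\cite{Co}). We write $\GOp_w(r)$ for the part of degree $w$. For $r\geq1$, the top part is $\LOp(r)=\GOp_{r-1}(r)$.

Let $\M$ be the symmetric monoidal stable $\infty$-category of right $\POp$-modules (see~\cite{FrM} for a model). It contains dg-modules as the objects concentrated in arity zero. The object $X=\POp$ satisfies $\Hom(X^{\otimes r},M)=M(r)$, so that its endomorphism operad is $\POp$. An \emph{algebra} is a unital $E_1$-algebra, and $\Map$ without subscript denotes the space of algebra morphisms. We use the following standard results.

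\begin{enumerate}
\item[(F1)] The space $\Map_{\Op}(\EOp_n,\POp)$ is the space of non-unital $E_n$-structures on $X$, or of augmented $E_n$-structures on $k\oplus X$~\cite[\S5.4.4]{HA}. An $E_2$-algebra is the same as an algebra in the category of algebras~\cite[Theorem 5.1.2.2]{HA}.

\item[(F2)] An algebra $A$ in a presentably symmetric monoidal $\infty$-category has a center $\z$. This is an $E_2$-algebra such that $\Map(S,\z)$ is the space of algebra morphisms $S\otimes A\to A$ which restrict to the identity of $A$. Restriction to $S$ corresponds to a morphism $\ev:\z\to A$. The underlying algebra of $\z$ is the Hochschild cochain complex with its cup product~\cite[\S5.3.1]{HA}.

\item[(F3)] For a connective algebra $Y$ and $w\geq1$, the morphism $\tau_{\leq w}Y\to\tau_{\leq w-1}Y$ is naturally a square-zero extension by $H_w(Y)[w]$. The lifts of a morphism with source $S$ along a square-zero extension by $M$ are the null-homotopies of a point of $\Der(S,M[1])$~\cite[\S7.4.1]{HA}.
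\end{enumerate}

In \S\S\ref{Center}--\ref{Extension}, we fix an admissible operad $\POp$ and a multiplication $m$. We write $A=k\oplus X$ for the algebra in $\M$ defined by $m$.

\section{The center of the universal algebra and its reduction}\label{Center}

In this section we construct the algebras $N$ and $k_m$, and we prove that $k_m$ is \'etale.

\subsubsection{Morphisms on tensor powers}\label{Cells}
Let $S=A^{\otimes s}$. This algebra is the cobar construction on the $s$-th tensor power of the bar construction of $X$. Hence it is obtained from $k$ by attaching one cell $X^{\otimes r}[r-1]$ for each $(r_1,\dots,r_s)\in\mathbb{N}^s$ with sum $r\geq1$, in order of increasing $r$. By induction on the cells,
\begin{equation}\label{Discrete}
\text{$\Map(S,Y)$ is discrete if $H_i(Y(r))=0$ for all $i\geq r\geq1$.}
\end{equation}
For a bimodule $M$, the complex $\Der(S,M)[-1]$ is the $s$-fold Hochschild complex $\prod M(r)[-r]$, with the product over the same indices.

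For $y\in H_0(Y(1))$, we let $\Map^y(S,Y)$ be the union of the components which send each of the $s$ generators of $S$ to $y$.

By~\eqref{Discrete}, the spaces $\Map(A^{\otimes s},A)$ are discrete. The spaces $\Map(A^{\otimes s},k)$ are contractible, so augmentations involve no choice. It follows from (F1) that \emph{the fiber in Theorem~\ref{ThmA} is the set of associative unital products $\nu\in\pi_0\Map(A\otimes A,A)$}.

\subsubsection{The weight filtration}
Filter $\POp$ by its connective covers $F^w\POp=\tau_{\geq w}\POp$, and call $w\geq0$ the weight. Then $\gr\POp\simeq\GOp$. We work with complete filtered right modules and completed tensor products. The functor $\gr$ is symmetric monoidal, detects equivalences, and preserves limits and colimits. We use the same letter for a filtered object and for its term $F^0$.

The multiplication makes $A$ a filtered algebra, and $\gr A$ is $\GOp^+$ with its commutative product. The center of $A$ is a filtered $E_2$-algebra with components
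\[
\z(s)=\prod_{r\geq0}A(r+s)[-r].
\]
This formula shows that $F^0\z$ is the center of $A$ in $\M$, and that $\z_{\GOp}=\gr\z$ is the center of $\GOp^+$. In particular, the graded $E_2$-algebra $\z_{\GOp}$ does not depend on $(\POp,m)$, and it is defined over $\ZZ$. We write its elements in Hochschild variables $x_1,\dots,x_r$ and external variables $y_1,\dots,y_s$. We set $Z=\z(0)$ and $Z_{\GOp}=\z_{\GOp}(0)$.

Let $\Phi\subset\z_{\GOp}$ be spanned by the products of Lie monomials each of which contains at most one $x_i$. By the Leibniz rule, $\Phi$ is a dg-subalgebra and a right $\GOp$-submodule. It contains the cycles $e_0=y$ and $a_0=[y,x]$, of arity $1$ and degree $0$. Their weights are $0$ and $1$, and
\begin{equation}\label{Leibniz}
e_0\circ\mu=e_0e_0,\qquad a_0\circ\mu=a_0e_0+e_0a_0.
\end{equation}

\begin{lemm}\label{Free}
The cup product $Z_{\GOp}\otimes\Phi\to\z_{\GOp}$ is a weak equivalence. The homology $H_*(\Phi)$ is the free commutative algebra in $\Sigma_*$-objects on the two copies $e_0\circ\LOp$ and $a_0\circ\LOp$ of $\LOp$.
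\end{lemm}

\begin{proof}
Consider the fibration of configuration spaces which forgets the points $y_j$. It satisfies the Leray--Hirsch theorem, so $\GOp^+(r+s)$ is a cofree comodule over the coalgebra $\GOp^+(r)$. The coinvariants are the homology of the fiber, of rank $(r+1)\cdots(r+s)$. They contain the corresponding component $\Phi(r,s)$ of $\Phi$, whose monomials are represented by cycles in which the $x_i$ do not move. Now
\begin{equation}\label{Cobar}
\Phi(r,-)=\GOp^+\otimes T^{\otimes r},
\end{equation}
where $T$ is the multilinear tensor algebra on the operators $[y_j,-]$. Thus $\Phi(r,s)$ is a direct summand of the same rank as the coinvariants, and is equal to them.

Filter $\GOp^+(r+s)$ by the preimages of $\GOp^+_{\leq d}(r)\otimes\GOp^+(r+s)$ under the coaction. This filtration is cosimplicial in $r$ and finite in each weight. Its quotients are $\GOp^+_d(r)\otimes\Phi(r,s)$. For $z\in\GOp^+_d(i)$ and $\varphi\in\Phi(j,s)$, the leading term of $z\cup\varphi$ is
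\[
(z\,x_{i+1}\cdots x_{i+j})\otimes(x_1\cdots x_i\,\varphi).
\]
This is the Alexander--Whitney map. The first assertion follows from the Eilenberg--Zilber theorem.

Under~\eqref{Cobar}, the differential of $\Phi$ is that of the cobar complex of the Hopf algebra $T$. In a Poincar\'e--Birkhoff--Witt basis of $T$, the coproduct is the unshuffle of Lie monomials. The normalized cobar complex therefore splits into complexes of ordered partitions of finite sets of Lie monomials. These are the cellular complexes of permutohedra. Each contributes one class, the cup product of the corresponding cycles $a_0\circ\ell$. This gives the stated basis. Finally $H_*(\Phi)$ is commutative, since by the first assertion it embeds in $H_*(\z_{\GOp})$.
\end{proof}

\subsubsection{The reduced center}
We have $\gr^0Z\simeq k$, and hence morphisms of filtered $E_2$-algebras $k\leftarrow Z\to\z$. Regard these as algebras in the category of algebras, and form the filtered algebras
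\[
N=k\otimes_Z\z,\qquad R=k\otimes_Zk.
\]
The second is an augmented bialgebra, whose underlying coalgebra is the bar construction of $Z$. We write $\epsilon:R\to k$ for the augmentation and $R^j$ for the $j$-th completed tensor power. We set $U=H_0(R)$ and $U_{\GOp}=H_0(\gr R)$.

Let $\bar Z_{\GOp}$ be the part of positive weight of $Z_{\GOp}$. It lies in degrees $\leq-1$, and $\gr R$ is its bar construction. Thus $\gr R$ lies in degrees $\leq0$ and is finite free in each weight and degree. By completeness, the $R^j$ are coconnective, the filtration of $U$ is complete and separated, and
\begin{equation}\label{GrU}
\gr U\subset U_{\GOp}\quad\text{as graded algebras.}
\end{equation}

\begin{prop}\label{Reduction}
\textup{(a)} The module $W=H_0(N(1))$ is free of rank $2$. Products and right actions give an isomorphism
\[
\bigoplus_{I_1,\dots,I_j}\ \bigotimes_{i=1}^j\bigl(W\otimes\LOp(I_i)\bigr)\xrightarrow{\ \cong\ }H_*(N(r)),
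\]
where the sum is over the partitions of $\{1,\dots,r\}$, with blocks ordered by their least elements. Moreover $\gr H_*(N)=H_*(\Phi)$.

\textup{(b)} The algebra $\z$ is the totalization of a cosimplicial algebra $N^j=R^j\otimes N$. One coface $N\to R\otimes N$ is $1\otimes\id$, and the codegeneracy is $\epsilon\otimes\id$.
\end{prop}

We write $\delta:N\to R\otimes N$ for the other coface.

\begin{proof}
By Lemma~\ref{Free}, the composite $\Phi\to\z_{\GOp}\to\gr N$ is an equivalence. In arity $1$ its homology lies in degree $0$, so $e_0$ and $a_0$ lift to a basis of $W$. These two classes generate $H_*(\Phi)$ under products and the right action. Hence the weight spectral sequence degenerates, and (a) follows.

For (b), take the cosimplicial resolution of $\z$ by the monad $k\otimes_Z-$. Its terms are $R^j\otimes N$. No further completion is needed, because each $N(r)$ has a finite filtration with perfect quotients. Let $I$ be the fiber of $Z\to k$. The fiber of $\z\to\Tot_jN^\bullet$ is $I\otimes_Z\cdots\otimes_ZI\otimes_Z\z$, with $j+1$ factors $I$. Its associated graded vanishes in weights $\leq j$, so the limit of these fibers is zero.
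\end{proof}

\subsubsection{The quadratic algebra}\label{Quadratic}
The right action of $\mu$ defines a coassociative coproduct
\[
W\to H_0(N(2))\cong W\otimes W.
\]
Let $k_m$ be the dual algebra. The projection $W\to\gr^0W=k$ is an idempotent of $k_m$. By~\eqref{Leibniz}, left and right multiplication by this idempotent induce the identity on $\gr k_m$. They are thus invertible idempotent operators, and are equal to the identity. So $k_m$ is unital, with a basis of the form $(1,y)$, and in particular it is commutative. Its formation commutes with base change, as one checks on associated graded objects.

A morphism $k_m\to k$ is the same as an element $e\in W$ of counit $1$ such that $e\circ\mu=ee$. We call such an element \emph{group-like}. The maps $\z\to N$ and $\ev:\z\to A$ are both equivalences on $\gr^0$. Consequently, the map $H_0(\z(1))\to H_0(A(1))=k$ induced by $\ev$ is the composite of $H_0(\z(1))\to W$ with the counit.

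\begin{prop}\label{Etale}
The algebra $k_m$ is \'etale. Every morphism $\EOp_2\to\POp$ which extends $m$ is a weak equivalence.
\end{prop}

\begin{proof}
A morphism extending $m$ acts in homology by $\mu\mapsto\mu$ and $\lambda\mapsto b\lambda$, for some $b\in k$. We must show that $b$ and the discriminant of $k_m$ are units. We may therefore assume that $k$ is an algebraically closed field of characteristic $p$.

The group $C_p$ acts freely on the partitions of $\{1,\dots,p\}$ with $j$ blocks when $1<j<p$. The Tate spectral sequence of $\POp(p)$ thus has only the two rows $0$ and $p-1$. It converges to zero by admissibility. Hence its differential
\begin{equation}\label{Tate}
\widehat H^0(C_p,k)\to\widehat H^p(C_p,\LOp(p))
\end{equation}
is nonzero. The morphism $\EOp_2(p)\to\POp(p)$ is the identity on row $0$ and multiplication by $b^{p-1}$ on row $p-1$. Naturality of~\eqref{Tate} gives $b\neq0$.

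Suppose that $k_m=k[y]/(y^2)$, and let $(e,a)$ be the basis dual to $(1,y)$. Then $e\circ\mu=ee$ and $a\circ\mu=ae+ea$, and $a$ spans $F^1W$. We first check that $H_*(N)$ is commutative. Use subscripts to indicate variables. We have $e_1e_2=e_2e_1$, because $\mu$ is symmetric. Since $\gr H_*(N)$ is commutative, we also have
\[
a_1a_2=a_2a_1,\qquad e_1a_2=a_2e_1+c\,a_1a_2
\]
for some $c\in k$. Substitute a product for the second variable of the last identity:
\[
e_1(a_2e_3+e_2a_3)=(a_2e_3+e_2a_3)e_1+c\,a_1(a_2e_3+e_2a_3).
\]
On moving $e_1$ to the right in the left-hand side, this becomes $c(e_2a_1-a_1e_2)a_3=0$, that is, $c^2a_1a_2a_3=0$. Hence $c=0$. The right action then shows that all the generators $w\circ\ell$ of $H_*(N)$ commute.

It follows that $C_p$ permutes the summands in Proposition~\ref{Reduction}(a). So the Tate spectral sequence of $N(p)$ also has only the rows $0$ and $p-1$. Consider the equivariant map $\POp(p)\to N(p)$ given by the right action on $a$. On $H_0$, it sends the generator to the norm of $a_1e_2\cdots e_p$, so it vanishes on $\widehat H^0$. On $H_{p-1}$, it is the split injection $\LOp(p)\to W\otimes\LOp(p)$. Naturality forces~\eqref{Tate} to vanish, which is a contradiction.
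\end{proof}

\section{The automorphisms of the universal algebra}\label{Automorphisms}

We now show that $A$ has no nontrivial automorphism with coefficients in $R$ which reduces to the identity.

\subsubsection{The coefficient algebra}\label{Coefficients}
Let $D$ be a dg-algebra. A morphism $A\to D\otimes A$ is a Maurer--Cartan element $(f_1,f_2,\dots)$, with coefficients in $D$, of the convolution $A_\infty$-algebra $\prod_{r\geq1}\POp(r)[-r]$. Transfer this $A_\infty$-structure to $\prod_{r\geq1}\GOp(r)[-r]$. The transfer formulas converge for the arity filtration. The cobar construction on the continuous dual is a cofibrant dg-algebra $\Omega$, generated by $\bigoplus_{r\geq1}\GOp(r)^\vee[r-1]$, such that
\[
\Map(A,D\otimes A)\simeq\Map(\Omega,D).
\]
The generators have degrees $\geq0$. Set $B=H_0(\Omega)/(f_1-1)$. For coconnective $D$ we obtain
\begin{equation}\label{Corep}
\Map^1(A,D\otimes A)\simeq\Hom_{k\text{-alg}}(B,H_0(D)).
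\end{equation}
The identity of $A$ defines an augmentation of $B$, whose kernel we call $J$.

The associative algebra $B$ is generated by the modules $\LOp(r)^\vee$, for $r\geq2$, to which we give weight $r-1$. Its relations are indexed by the modules $\GOp_{r-2}(r)^\vee$. In a relation of arity $r$, a term with factors of arities $r_1,\dots,r_j$ satisfies $\sum r_i\leq r$, with strict inequality if $j=1$. Its weight is therefore at most $r-2$. The terms of weight exactly $r-2$ form the equation
\begin{equation}\label{Leading}
\sum_i\pm f_{r-1}\circ_i\mu=\sum_{i+j=r}\pm f_if_j.
\end{equation}
Let $B_{\GOp}$ be the graded algebra defined by the relations~\eqref{Leading}. It is the algebra $B$ of the commutative multiplication of $\GOp$. For the increasing weight filtration of $B$, we get a surjection
\begin{equation}\label{GrB}
B_{\GOp}\twoheadrightarrow\gr B.
\end{equation}
With $f_1=1$, equation~\eqref{Leading} is the Maurer--Cartan equation of $\bar Z_{\GOp}$. Hence the coalgebra $U_{\GOp}$ is the graded dual of the algebra $B_{\GOp}$.

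The next lemma is close to Turchin's computation of the upper diagonal in the Hochschild homology of $\GOp$~\cite{Tu}. We prove the form that we need.

\begin{lemm}\label{Divided}
Let $k$ be a field of characteristic $p$. The algebra $B_{\GOp}$ has a basis $(\gamma_w)_{w\geq0}$, with $\gamma_w$ of weight $w$, such that $\gamma_i\gamma_j=\binom{i+j}{i}\gamma_{i+j}$. The algebra $U_{\GOp}$ is the polynomial algebra on the class $\xi=[\lambda]$, of weight $1$.
\end{lemm}

\begin{proof}
\emph{The elements $\gamma_w$.} We first work over $\ZZ$. Let $V_u$ be the unital Gerstenhaber algebra over $\ZZ[u]$ with basis $1,g,h$ in degrees $0,0,-1$, defined as follows. All products of $g$ and $h$ vanish, $[g,g]=[h,h]=0$, and $[h,g]=ug$. The universal solution of~\eqref{Leading} satisfies
\[
f_{w+1}(g,h,\dots,h)=\gamma_wu^wg
\]
for some $\gamma_w\in B_{\GOp}$. Put $\gamma(u)=\sum_w\gamma_wu^w$.

Let $V$ be the $(u,v)$-adic completion of $V_u\otimes V_v$, with generators $g_1,h_1,g_2,h_2$. The $A_\infty$-morphism $f$ induces an $A_\infty$-functor on the dg-category of Maurer--Cartan elements of $V$, with coefficients in $B_{\GOp}$. Its components are obtained by inserting these elements between the arguments of the $f_r$. It fixes the objects $0$, $h_1$ and $h_1+h_2$, since all brackets of the $h_i$ vanish. We have closed morphisms
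\[
0\xrightarrow{\ g_1\ }h_1\xrightarrow{\ g_2\ }h_1+h_2.
\]
A Lie monomial in the four generators vanishes if it involves both tensor factors. Therefore the functor multiplies $g_1$ by $\gamma(u)$ and $g_2$ by $\gamma(v)$, and its quadratic component vanishes on $(g_1,g_2)$. Since $[h_1+h_2,g_1g_2]=(u+v)g_1g_2$, it multiplies $g_1g_2$ by $\gamma(u+v)$. Thus $\gamma(u+v)=\gamma(u)\gamma(v)$, which is the stated product formula.

Still over $\ZZ$, the element $\xi$ is primitive in the bialgebra $U_{\GOp}$, and $\langle\gamma_1,\xi\rangle=\pm1$. Hence $\langle\gamma_1^w,\xi^w\rangle=\pm w!$. Since $\gamma_1^w=w!\,\gamma_w$, we get
\begin{equation}\label{Pairing}
\langle\gamma_w,\xi^w\rangle=\pm1.
\end{equation}

\emph{A bound on the generators.} We now work over $k$. The indecomposables of $B_{\GOp}$ are dual to $H_{-1}(Z_{\GOp})$. We claim that this space has dimension at most $1$ in weight $w$, and vanishes unless $w$ is a power of $p$.

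The cohomology algebra $\GOp^+(r)^\vee$ is Koszul, by Priddy's criterion~\cite{Pr} applied to the Arnold basis. Its quadratic dual $K(r)$ is the algebra of infinitesimal braids, with generators $t_{ij}$. Therefore the cosimplicial module $\GOp^+(\bullet)$ is weakly equivalent to the bar construction of the cosimplicial algebra $K(\bullet)$.

The augmentation ideal $\bar K(r)$ vanishes for $r\leq1$. By the Eilenberg--Zilber theorem, the part of bar length $j$ has total homology in degrees $\leq j-2j=-j$. Hence $H_{-1}(Z_{\GOp})$ is a subquotient of the space of cocycles in $\bar K(2)=t_{12}k[t_{12}]$. In weight $w$, the cocycle equation is
\[
t_{23}^w-(t_{13}+t_{23})^w+(t_{12}+t_{13})^w-t_{12}^w=0.
\]
Make the variables commute and set $t_{23}=0$. We find that $w$ is a power of $p$, which proves the claim.

The element $\xi^{p^i}$ is primitive, so $\gamma_{p^i}$ is indecomposable by~\eqref{Pairing}. By the claim, the $\gamma_{p^i}$ generate $B_{\GOp}$, and so the $\gamma_w$ span it. Equation~\eqref{Pairing} now gives both assertions.
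\end{proof}

\begin{lemm}\label{Unramified}
Let $k$ be a field of characteristic $p$. If $m$ extends to $\EOp_2$, then $J=J^2$.
\end{lemm}

\begin{proof}
Apply~\eqref{Corep} to the dual numbers. This embeds the dual of $J/J^2$ in $H_0\Der(A,A)=H_{-1}(Z)$. Since $\bar Z_{\GOp}$ lies in degrees $\leq-1$, a nonzero class in $H_{-1}(Z)$ has a nonzero leading term in $H_{-1}(Z_{\GOp})$. The bar suspension $H_{-1}(Z_{\GOp})\to U_{\GOp}$ is injective. Hence the suspension of such a class is a nonzero primitive element of $U$. We show that there is no such element.

The rotation of the discs defines a loop of multiplications, and hence an $A_\infty$-automorphism $\theta$ of $A$ with $\theta_1=\id$. In arity $2$ this loop is the fundamental class of the circle. So $\theta_2$ represents $\pm b\lambda$, where $b\neq0$ by Proposition~\ref{Etale}. The difference $\tau=\theta-\id$ is a Maurer--Cartan element of $F^1Z$. The sum $\sum_{j\geq0}[\tau|\cdots|\tau]$, with $j$ entries, is thus a group-like element $1+z$ of $U$, and the leading term of $z$ is $\pm b\xi$.

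By~\eqref{GrU} and Lemma~\ref{Divided}, we obtain $U=k[[z]]$, with the coproduct of the multiplicative formal group. A primitive series $q$ satisfies
\[
q(z^p)=q((1+z)^p-1)=p\,q(z)=0,
\]
and so vanishes.
\end{proof}

\begin{prop}\label{Rigid}
Let $m'$ be a second multiplication on $\POp$, with associated algebra $A'$. Assume that:
\begin{enumerate}
\item[(i)] either $k$ is a field,
\item[(ii)] or $m'$ extends to $\EOp_2$ over the algebraic closure of $k/\mathfrak{p}$, for each maximal ideal $\mathfrak{p}$.
\end{enumerate}
If $g\in\Map^1(A',R\otimes A')$ satisfies $(\epsilon\otimes\id)g=\id$, then $g=1\otimes\id$.
\end{prop}

\begin{proof}
Let $B'\supset J'$ be attached to $m'$. By~\eqref{Corep}, the morphism $g$ corresponds to an algebra morphism $\phi:B'\to U$ with $\phi(J')\subset F^1U$. We must show that $\phi(J')=0$.

(i) Lift $\gamma_{p^i}$ to an element $y_i\in B'$ of filtration $p^i$. By~\eqref{GrB} and Lemma~\ref{Divided}, the power $y_i^p$ has filtration less than $p^{i+1}$. It is therefore a linear combination of monomials $y_0^{n_0}\cdots y_i^{n_i}$ with all $n_j<p$. If $\phi(y_0),\dots,\phi(y_{i-1})$ are scalars, it follows that $\phi(y_i)$ is algebraic over $k$.

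On the other hand, $\gr U\subset k[\xi]$ is a domain. The powers of a nonzero element of $F^1U$ thus have distinct leading weights, and are linearly independent. So the algebraic elements of $U$ are the scalars. By induction $\phi(B')=k$, and hence $\phi(J')=0$.

(ii) By Lemma~\ref{Unramified}, we have $\mathfrak{p}(J'/J'^2)=J'/J'^2$ for every maximal ideal $\mathfrak{p}$. Suppose that $\phi(J')\subset F^wU$, with $w\geq1$. Then $\phi$ induces a linear map $J'/J'^2\to\gr^wU$. Its image is finitely generated, because $k$ is noetherian, and so it vanishes by Nakayama's lemma. Thus $\phi(J')\subset\bigcap_wF^wU=0$.
\end{proof}

\section{The extension of multiplications}\label{Extension}

A unital product $\nu:A\otimes A\to A$ corresponds by (F2) to a section $\sigma:A\to\z$ of $\ev$. The image in $W$ of the generator of $A$ is group-like, by \S\ref{Quadratic}. In view of \S\ref{Cells} and Proposition~\ref{Etale}, Theorem~\ref{ThmA} reduces to the following assertion: \emph{each group-like element comes from exactly one section, and the corresponding product is associative}.

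Fix a group-like element $e$. Since $k_m$ is \'etale, it then splits, and $W$ has a basis of group-like elements $e_+=e$ and $e_-$.

\begin{lemm}\label{Split}
The map $H_0(\z(1))\to W$ is bijective. The elements $e_\pm$ induce an isomorphism $\GOp^+\otimes\GOp^+\cong H_*(N)$ of algebras in right $\GOp$-modules.
\end{lemm}

\begin{proof}
The complexes $N^j(1)$ are coconnective. Hence $H_0(\z(1))$ is the equalizer of the two cofaces $W\to U\otimes W$. Write $\delta(e_+)=u_+\otimes e_++u_-\otimes e_-$. The relation $\delta(e_+)\circ\mu=\delta(e_+)\delta(e_+)$, read in $U\otimes H_0(N(2))$, shows that $u_+$ and $u_-$ are idempotent. Their augmentations are $1$ and $0$. As the filtration of $U$ is separated, we get $u_+=1$ and $u_-=0$. The same applies to $e_-$, and the first assertion follows.

By Proposition~\ref{Reduction}(a), the map $H_*(\z)\to H_*(N)$ is therefore surjective, so $H_*(N)$ is commutative. The second assertion follows from the same proposition.
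\end{proof}

\subsubsection{An acyclic Hochschild complex}\label{Acyclic}
Let $M=H_*(N)/(\GOp^+\otimes1)$, regarded as a bimodule through $e_+$. The module $M(r)$ is a direct sum over the colorings of the variables by $\pm$ in which at least one variable is negative. We claim that its $s$-fold Hochschild complex has a contracting homotopy which lowers the total arity by one.

In this complex, the variables are arranged in $s$ rows. An inner coface doubles a variable and keeps its color. An outer coface adds a positive variable at the end of a row. The number of maximal negative blocks in each row is thus preserved. Once these numbers are fixed, we have a multicomplex indexed by the lengths of the negative blocks and of the positive blocks around them.

Consider the direction of the first negative block, of length $l\geq1$. Its differential is $\sum_{i=1}^l(-1)^id^i$, where $d^i$ doubles the $i$-th variable of the block. Let $h$ substitute the unit of $\GOp^+$ for the first variable of the block if $l\geq2$, and let $h=0$ if $l=1$. Then $hd^1=\id$, and $hd^i=d^{i-1}h$ for $i\geq2$. Moreover $h$ commutes with the cofaces in the other directions. With the usual signs, $h$ is the required homotopy.

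\begin{lemm}\label{Side}
There are a multiplication $m'$ on $\POp$ and a morphism $f\in\Map^e(A',N)$.
\end{lemm}

\begin{proof}
We adapt Kadeishvili's induction~\cite{Ka}. Represent $N$ by a dg-algebra in right $\POp$-modules. We look for $m'=\sum_{r\geq2}m'_r$ and $f=\sum_{r\geq1}f_r$, with $m'_r\in\POp(r)_{r-2}$ and $f_r\in N(r)_{r-1}$, such that
\[
\alpha=dm'+m'\circ m'\quad\text{and}\quad\beta=df+f\cdot f-f\circ m'
\]
vanish. Here $\circ$ is the signed sum of the partial compositions. For any $m'$ and $f$, we have
\begin{equation}\label{Bianchi}
d\alpha=\pm[\alpha,m'],\qquad d\beta=\pm[\beta,f]\pm\beta\circ m'\pm f\circ\alpha.
\end{equation}
Let $f_1$ represent $e$ and let $m'_2$ represent $\mu$. Since $e$ is group-like, we can choose $f_2$ so that $\beta_2=0$.

Suppose that $\alpha$ and $\beta$ vanish in arities less than $r$, where $r\geq3$. By~\eqref{Bianchi}, $\alpha_r$ is a cycle and $f_1\circ\alpha_r$ is a boundary. The map $e:\GOp\to H_*(N)$ is injective, so we can choose $m'_r$ with $\alpha_r=0$. Then $\beta_r$ and $\alpha_{r+1}$ are cycles.

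In arity $r+1$, equation~\eqref{Bianchi} says that the Hochschild coboundary of $[\beta_r]$ is $\pm e\circ[\alpha_{r+1}]$. Thus $[\beta_r]$ defines a Hochschild cocycle with values in $M$. By \S\ref{Acyclic}, the class $[\beta_r]$ is the sum of the coboundary of a class in $H_*(N(r-1))$ and of a class in $e\circ\GOp(r)$. We cancel these two terms by adding cycles to $f_{r-1}$ and to $m'_r$. This does not affect the equations already solved. We can now choose $f_r$ so that $\beta_r=0$. Each component is modified finitely often, so the process converges.
\end{proof}

\begin{lemm}\label{Compare}
Let $D$ be a coconnective dg-algebra, and let $S$ be a tensor power of $A$ or of $A'$. Then $f$ induces a bijection of discrete spaces
\[
\Map^1(S,D\otimes A')\xrightarrow{\ \simeq\ }\Map^{1\otimes e}(S,D\otimes N).
\]
\end{lemm}

\begin{proof}
Both spaces are discrete by~\eqref{Discrete}. We compare the Postnikov towers of $A'$ and $N$, tensored with $D$. These towers are eventually constant in each arity.

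At stage $0$ the targets are coconnective. A morphism is then determined by its effect on $H_0(S)$, and hence by the images of the generators. So both spaces are points at this stage.

By (F3), it now suffices to prove that $\Der(S,D\otimes M_w)=0$, where $M_w=H_w(N)/H_w(A')$. This complex is the limit of the arity truncations of the Hochschild complex of $M_w$, tensored with $D$. The homotopy of \S\ref{Acyclic} shows that the transition maps of this tower are null-homotopic. The limit therefore vanishes.
\end{proof}

\subsubsection{Proof of Theorem~\ref{ThmA}}
We run the following argument twice. The first time, $k$ is a field, and hypothesis (i) of Proposition~\ref{Rigid} holds. The second time, $k$ is arbitrary, and hypothesis (ii) holds by the case of fields applied to $m'$.

Let $S$ be as in Lemma~\ref{Compare}. By Proposition~\ref{Reduction}(b) and Lemma~\ref{Split}, the space $\Map^e(S,\z)$ is the totalization of the discrete spaces $\Map^{1\otimes e}(S,N^j)$. Hence
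\begin{equation}\label{Equalizer}
\Map^e(S,\z)=\{\,q\in\Map^e(S,N)\mid\delta q=1\otimes q\,\}.
\end{equation}

By Lemma~\ref{Compare}, we can write $\delta f=(\id\otimes f)g$ with $g\in\Map^1(A',R\otimes A')$. Applying the codegeneracy, and the same lemma for $D=k$, we get $(\epsilon\otimes\id)g=\id$. Proposition~\ref{Rigid} gives $g=1\otimes\id$. By~\eqref{Equalizer}, the morphism $f$ thus lifts to $\tilde f:A'\to\z$.

The composite $\ev\,\tilde f:A'\to A$ preserves the generator, by \S\ref{Quadratic}, and so is an equivalence. Therefore $\sigma=\tilde f(\ev\,\tilde f)^{-1}$ is a section of $\ev$ associated to $e$.

For $S=A^{\otimes s}$, consider the maps
\[
\Map^1(S,A)\xrightarrow{\ \sigma_*\ }\Map^e(S,\z)\to\Map^e(S,N).
\]
The composite is bijective by Lemma~\ref{Compare}, and the second map is injective by~\eqref{Equalizer}. So $\sigma_*$ is bijective, and
\begin{equation}\label{Unique}
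q=\sigma\,\ev\,q\quad\text{for all }q\in\Map^e(S,\z).
\end{equation}
For $s=1$, this shows that $\sigma$ is the only section associated to $e$.

Let $\nu:A\otimes A\to A$ be the unital product defined by $\sigma$. The morphisms $\nu(\nu\otimes\id)$ and $\nu(\id\otimes\nu)$ restrict to the identity on the last factor. By (F2), they correspond to morphisms $q,q':A^{\otimes2}\to\z$. By unitality, $q$ and $q'$ restrict to $\sigma$ on each factor, and $\ev\,q=\ev\,q'=\nu$. Equation~\eqref{Unique} gives $q=q'$. Thus $\nu$ is associative, and the theorem is proved.\qed

\section*{Applications}

We first take $\POp=\EOp_2$ and $k=\ZZ$. By Theorem~\ref{ThmA}, each multiplication extends in exactly two ways, and both extensions are homotopy automorphisms. After rescaling by $-1$, the same holds for a morphism $\EOp_1\to\EOp_2$ which sends the product to $-\mu$. Hence \emph{the restriction map}
\[
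\haut_{\Op}(\EOp_2)\to\Map_{\Op}(\EOp_1,\EOp_2)
\]
\emph{is, up to homotopy, a double covering of the components which send the product to $\pm\mu$}. This is an integral chain version of the principle that the pentagon implies the hexagons.

\medskip
When $k_m$ does not split, it classifies the pair $(\POp,m)$.

\begin{mainthm}
Assume that $k$ has trivial Picard group. Then $(\POp,m)\mapsto k_m$ is a bijection from the admissible operads with multiplication, up to weak equivalence under $\EOp_1$, to the isomorphism classes of quadratic \'etale $k$-algebras. In particular, there is one such pair over $\ZZ$, and there are exactly two over $\ZZ_p$ and over each finite field.
\end{mainthm}

\begin{proof}
The reflection in the horizontal axis defines an action of $\ZZ/2$ on $\EOp_2$ under $\EOp_1$. Over $\ZZ$, it sends $\lambda$ to $-\lambda$. The identity and the reflection are therefore the two extensions of the standard multiplication. By base change in Theorem~\ref{ThmA}, the automorphisms of $\EOp_2$ under $\EOp_1$ form the constant sheaf $\ZZ/2$ on finite \'etale $k$-algebras.

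The same theorem shows that every pair $(\POp,m)$ becomes equivalent to $\EOp_2$ over $k_m$, and that $\operatorname{Spec}k_m$ is its torsor of trivializations. Complexes, and hence operads, satisfy Galois descent. So this torsor determines the pair, and every $\ZZ/2$-torsor defines a twisted form of $\EOp_2$. The homology of such a form is $\GOp$ with its bracket twisted by an invertible module, which is trivial by hypothesis. The form is admissible, because perfection descends.
\end{proof}

Finally, the recognition theorem lifts to the sphere spectrum $\mathbb{S}$. Let $E_n$ denote the non-unitary topological operad of little $n$-discs.

\begin{mainthm}
Let $\POp$ be a non-unitary operad in spectra with bounded below components, and let $m:\Sigma^\infty_+E_1\to\POp$ be a morphism. Assume that $\ZZ\otimes\POp$ is admissible and that $m$ induces a multiplication on it. Then $m$ extends to an equivalence $\Sigma^\infty_+E_2\simeq\POp$.
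\end{mainthm}

\begin{proof}
The spectra $\POp(r)$ are connective by the Hurewicz theorem. Define $A$ in spectral right $\POp$-modules as before. Its endomorphism operad $O(s)=\Map(A^{\otimes s},A)$ is the limit of the operads
\[
O_j(s)=\Map(A^{\otimes s},\tau_{\leq j}\mathbb{S}\otimes A).
\]
Theorem~\ref{ThmA} gives a morphism $E_1\to O_0$. It suffices to lift it to $O$. Indeed, by (F1) a lift gives a morphism $\Sigma^\infty_+E_2\to\POp$ extending $m$. This morphism is a homology equivalence between connective spectra in each arity, and hence an equivalence.

We show that the fibers of $O\to O_0$ over the image of $E_1$ are contractible. The Postnikov tower of $\mathbb{S}$ consists of square-zero extensions by shifts of finite groups. So it is enough to prove that
\[
Q=\Der(A^{\otimes s},\FF_p\otimes A)[-1]
\]
vanishes for all $p$, where the bimodule structure is given by an iterated product. By Theorem~\ref{ThmA}, we may compute $Q$ for the standard structure of $\EOp_2$. By \S\ref{Cells}, the homology of $Q$ lies in degrees $\leq-1$.

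On the other hand, $\FF_p\oplus Q$ is the totalization of $C_*(Y;\FF_p)$, for a homotopy coherent $s$-fold cosimplicial space $Y$. The term $Y^{r_1,\dots,r_s}$ is the space of $r_1+\dots+r_s$ little discs. The cofaces are the Hochschild cofaces, and the codegeneracies forget discs. Thus $\FF_p\oplus Q$ is dual to the geometric realization of $C^*(Y;\FF_p)$.

The continuous $\FF_p$-cochain functor carries limits of $p$-profinite spaces to colimits of $E_\infty$-algebras. This is the form taken in~\cite{DAG} by the Eilenberg--Moore theorem for $p$-finite spaces. Moreover, $p$-profinite completion preserves $\FF_p$-cohomology, and realizations of $E_\infty$-algebras are computed on underlying complexes. Hence the realization of $C^*(Y;\FF_p)$ is the continuous cochain complex of the $p$-profinite space $\Tot\widehat Y_p$. Its dual has homology in degrees $\geq0$. We conclude that $Q=0$.
\end{proof}

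\end{document}
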